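\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Measure equivalence and acylindrical hyperbolicity]{Finitely presented groups measure equivalent to acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely presented group which is measure equivalent to an acylindrically hyperbolic group contains a stable free subgroup of rank two, and in particular Morse elements. No integrability is required of the coupling. It follows that acylindrical hyperbolicity is a measure equivalence invariant among CAT(0) groups and among Helly groups.
\end{abstract}

\maketitle

\section{Introduction}

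This note shows that hyperbolic directions can be carried across an arbitrary measure equivalence, provided that the group receiving them is finitely presented. Osin asked whether acylindrical hyperbolicity is a measure equivalence invariant \cite[Question 2.20(b)]{Osin}, and Bader and Sisto showed that, for finitely generated groups, it can be read off from the action on the Furstenberg-Poisson boundary \cite{BS}. An acylindrically hyperbolic group $G$ has $H^2_b(G,\ell^2(G))\neq 0$ \cite{Ham,HO}, and Monod and Shalom proved that this property is preserved by measure equivalence \cite{MS}. However, it does not single out any element of the other group. Geometric conclusions have mostly been drawn under integrability assumptions on the coupling, see \cite{BFS,DKLT}. We make no such assumption.

Countable groups $G$ and $H$ are \emph{measure equivalent} if they have commuting measure-preserving actions on a non-null standard measure space, the \emph{coupling}, and each action has a fundamental domain of finite measure. A subset of a finitely generated group is \emph{Morse} if, for each $\lambda$, the $(\lambda,\lambda)$-quasi-geodesics with endpoints on it stay in a bounded neighbourhood of it. An element is \emph{Morse} if it generates an infinite, undistorted, Morse subgroup. A finitely generated subgroup is \emph{stable} if it is undistorted, hyperbolic and Morse, in which case its elements of infinite order are Morse, see \cite{DT,Tran}.

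For a function $q$ of two variables we write
\[ \delta q(x,y,z)=q(y,z)-q(x,z)+q(x,y). \]
A \emph{quasi-cocycle} on a group $\Gamma$, with values in a Banach space $V$ on which $\Gamma$ acts by linear isometries, is an equivariant map $q:\Gamma\times\Gamma\to V$ such that $q(y,x)=-q(x,y)$ and $\delta q$ is bounded. The supremum of $\|\delta q\|$ is its \emph{defect}.

\begin{theorem}\label{thm:main}
Let $H$ be a finitely presented group which is measure equivalent to an acylindrically hyperbolic group. Then:
\begin{enumerate}
\item $H$ has an unbounded quasi-cocycle with values in $\ell^1(H)$.
\item $H$ contains a stable free subgroup of rank two.
\end{enumerate}
\end{theorem}

In particular $H$ has Morse elements, so all of its asymptotic cones have cut points \cite{DMS}. No finiteness assumption is made on the acylindrically hyperbolic group, other than countability. For groups of non-positive curvature we get a positive answer to Osin's question.

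\begin{cor}\label{cor:main}
Let $H$ act properly and cocompactly on a proper CAT(0) space, or properly and coboundedly on an injective metric space. If $H$ is measure equivalent to an acylindrically hyperbolic group, then $H$ is acylindrically hyperbolic. Moreover, among CAT(0) groups that are not virtually cyclic, containing a rank one isometry is a measure equivalence invariant.
\end{cor}

The injective case includes Helly groups and hierarchically hyperbolic groups \cite{HHP}. Where rank rigidity is known, one can approach such statements through vanishing theorems for bounded cohomology. No form of rank rigidity is used here.

We stress that we do not answer Osin's question for all finitely presented groups. For finitely generated groups, having Morse elements is weaker than being acylindrically hyperbolic \cite{OOS,AZ}, and we do not prove that every group $H$ as in Theorem \ref{thm:main} is acylindrically hyperbolic.

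\subsection*{Outline}
In Section \ref{sec:cocycle} we prove item (1) of Theorem \ref{thm:main}, see Theorem \ref{thm:cocycle}. We start from the quasi-cocycles of Rolli \cite{Rolli} and Hull-Osin \cite{HO}, and induce them following Monod-Shalom \cite{MS}. The new point is that a finite presentation lets us make the induced quasi-cocycles integrable.

In Section \ref{sec:morse} we show that an unbounded quasi-cocycle with values in $\ell^1(H)$ gives a stable free subgroup, see Theorem \ref{thm:morse}, and we deduce Corollary \ref{cor:main}.

\section{Couplings give quasi-cocycles}\label{sec:cocycle}

\subsection{Heuristics}

Think of a free group with generators $s,t$. For each $n$ one can record where a geodesic crosses a syllable $s^{\pm n}$. Around a geodesic triangle these records cancel except at the centre, so we get infinitely many integer-valued quasi-cocycles which share a single bound on their defects.

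When they are pulled back to $H$ through a coupling they need not be integrable. Their coboundaries are, however, and there is a bound on the sum over $n$. The Cayley complex of $H$ has finitely many orbits of $2$-cells, and a small integer is zero. So, for large $n$, the coboundary vanishes on every $2$-cell over most of the coupling. There we can integrate along paths and subtract the result. This removes the non-integrable part and does not change the coboundary.

\subsection{A sequence of integral quasi-cocycles}

In this section $G$ is a countable acylindrically hyperbolic group. We write $\mathbb N=\{1,2,\dots\}$.

\begin{lemma}\label{lem:omega}
There are $D>0$ and antisymmetric functions $\omega_n:G\times G\to\mathbb Z$, for $n\in\mathbb N$, with the following properties.
\begin{enumerate}
\item For all $a,b,c\in G$ we have $\sum_{n}\sum_{g\in G}|\delta\omega_n(ga,gb,gc)|\leq D$.
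\item For no $n$ is there a function $\gamma:G\times G\to\mathbb R$ with $\delta\gamma=\delta\omega_n$ and $\sup_{a,b}\sum_{g\in G}\gamma(ga,gb)^2<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 2.24]{DGO}, $G$ has a hyperbolically embedded subgroup $E=F\times K$, where $F$ is free on $s,t$ and $K$ is finite. For $u,v\in F$, a \emph{syllable} of the geodesic $[u,v]$ in the Cayley tree is a maximal subpath all of whose edges are labelled $s^{\pm1}$. Its endpoints are $p$ and $ps^n$ for unique $p\in F$ and $n\in \mathbb N$. We assign to it the indicator function of $pK\times\{n\}$, with sign $+$ if it is traversed from $p$ to $ps^n$ and sign $-$ otherwise. For $k,k'\in K$, let $r(uk,vk')\in\ell^1(E\times\mathbb N)$ be the sum of these functions. In a geodesic triangle, the syllables that avoid the centre cancel in pairs, and each side has at most one syllable containing the centre. Hence $r$ is a quasi-cocycle on $E$.

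We regard $r$ as taking values in $\ell^1(G\times\mathbb N)$, and extend it equivariantly to all pairs that lie in a common left coset of $E$. Hull and Osin \cite[Theorem 1.4 and Section 4]{HO} show that $r$ is the restriction to $E$ of a quasi-cocycle on $G$, given by
\[ (a,b)\mapsto\sum_{C\in \mathcal S(a,b)}\frac{1}{|\mathcal E(a,b;C)|}\sum_{(u,v)\in \mathcal E(a,b;C)}r(u,v). \]
Here $\mathcal S(a,b)$ is the finite set of cosets of $E$ separating $a$ from $b$, and $\mathcal E(a,b;C)\subseteq C\times C$ is the set of entrance-exit pairs in $C$ of relative geodesics from $a$ to $b$. The entrance points lie in a ball of uniform radius for an invariant locally finite metric on $C$, and so do the exit points \cite[Lemma 3.3(b)]{HO}. So the sets $\mathcal E(a,b;C)$ have uniformly bounded cardinality.

Therefore a positive integer multiple $q$ of the extension takes values in integer-valued functions. Let $D$ be a positive bound for its defect, let $q_n:G\times G\to\ell^1(G)$ be its components, and set $\omega_n(a,b)=q_n(a,b)(1)$. Since $q_n(a,b)(g)=\omega_n(g^{-1}a,g^{-1}b)$, item (1) holds.

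Suppose that $\gamma$ is as in item (2), and set
\[ \eta(a,b)(g)=q_n(a,b)(g)-\gamma(g^{-1}a,g^{-1}b). \]
Then $\eta$ is an equivariant map to $\ell^2(G)$ with $\delta\eta=0$, so $g\cdot\xi=g\xi+\eta(1,g)$ is an affine isometric action of $G$. The component $q_n$ vanishes on each of the subgroups $\langle s^{n+1},t\rangle$ and $\langle s^{n+2},t\rangle$. Each of them thus has bounded orbits, and hence a fixed point. The difference of the two fixed points is a $t$-invariant vector of $\ell^2(G)$, so it is zero. As the two subgroups generate $F$, the group $F$ has a fixed point, and $q_n$ is bounded on $F$ in the $\ell^2$-norm. But $\|q_n(1,(s^nt)^k)\|_2\geq\sqrt k$, a contradiction.
\end{proof}

\subsection{Inducing through the coupling}

We now fix a finitely presented group $H$ and a coupling $(\Sigma,m)$ of $G$ and $H$. Let $X$ and $Y$ be fundamental domains of finite measure for $G$ and $H$ respectively. We discard invariant null sets without comment. For $\sigma\in\Sigma$, define $\iota_\sigma:H\to G$ and $\kappa_\sigma:G\to H$ by
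\[ x^{-1}\sigma\in\iota_\sigma(x)X,\qquad a^{-1}\sigma\in\kappa_\sigma(a)Y. \]
For $g\in G$ and $h\in H$ we then have
\begin{equation}\label{eq:equiv}
\iota_{g\sigma}=g\iota_\sigma,\quad \iota_{h\sigma}(hx)=\iota_\sigma(x),\quad \kappa_{h\sigma}=h\kappa_\sigma,\quad \kappa_{g\sigma}(ga)=\kappa_\sigma(a).
\end{equation}
Set $\omega_{n,\sigma}(x,y)=\omega_n(\iota_\sigma x,\iota_\sigma y)$. Then $\omega_{n,h\sigma}(hx,hy)=\omega_{n,\sigma}(x,y)$, and Lemma \ref{lem:omega}(1) gives
\begin{equation}\label{eq:defect}
\sum_n\sum_{g\in G}|\delta\omega_{n,g\sigma}(x,y,z)|\leq D\qquad\text{for all }\sigma\in\Sigma\text{ and }x,y,z\in H.
\end{equation}

Choose a finite symmetric generating set $S\ni1$ for which $H$ has a presentation with relators of length three, and let $d$ be the word metric. A \emph{triangle} is a triple of elements of $H$ at pairwise distance at most $1$. Every closed edge path can be contracted by pushing it across triangles.

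\begin{lemma}\label{lem:good}
There are $n\in\mathbb N$ and an $H$-invariant set $\Sigma'\subseteq\Sigma$ with $m(Y\cap\Sigma')>0$ such that $\delta\omega_{n,\sigma}$ vanishes on all triangles for every $\sigma\in\Sigma'$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the finite set of triangles whose first vertex is $1$. Let $B_n$ be the set of those $\sigma$ for which $\delta\omega_{n,\sigma}$ is non-zero on some member of $\mathcal T$. Since $\omega_n$ is integer-valued, integrating \eqref{eq:defect} over $X$ gives
\[ \sum_n m(B_n)\leq|\mathcal T|\,D\,m(X). \]
Pick $n$ with $m(B_n)<m(Y)$ and set $\Sigma'=\Sigma-HB_n$. Every triangle is a translate of a member of $\mathcal T$, so the vanishing statement holds. Finally,
\[ m(Y\cap HB_n)\leq\sum_{h\in H}m(h^{-1}Y\cap B_n)=m(B_n)<m(Y).\qedhere \]
\end{proof}

We fix such $n$ and $\Sigma'$, and we drop $n$ from the notation. The group $H$ acts on functions on $\Sigma$ by $(hf)(\sigma)=f(h^{-1}\sigma)$.

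\begin{lemma}\label{lem:theta}
There is a quasi-cocycle $\theta:H\times H\to L^1(\Sigma)$ such that
\[ \delta\theta(x,y,z)(\sigma)=\mathbf 1_{\Sigma'}(\sigma)\,\delta\omega_\sigma(x,y,z). \]
\end{lemma}

\begin{proof}
Let $\sigma\in\Sigma'$. By Lemma \ref{lem:good}, the sum of $\omega_\sigma$ over the edges of a closed path is zero. So its sum $u_\sigma(x,y)$ over the edges of a path from $x$ to $y$ does not depend on the path, and $\delta u_\sigma=0$. Set $\theta(x,y)(\sigma)=\omega_\sigma(x,y)-u_\sigma(x,y)$ for $\sigma\in\Sigma'$, and $\theta(x,y)(\sigma)=0$ otherwise.

The map $\theta$ is equivariant and antisymmetric, and it has the required coboundary. By \eqref{eq:defect}, the $L^1$-norm of $\delta\theta(x,y,z)$ is at most $Dm(X)$. Moreover $\theta(x,y)=0$ when $d(x,y)\leq1$. So for a geodesic $x_0,\dots,x_k$ we have
\[ \theta(x_0,x_k)=-\sum_{i=1}^k\delta\theta(x_0,x_{i-1},x_i)\in L^1(\Sigma).\qedhere \]
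\end{proof}

We have to check that nothing was lost in passing to $\Sigma'$, which need not be $G$-invariant. Let $V=L^\infty(X,\ell^2(G))$, regarded as the space of measurable functions $f$ on $\Sigma$ for which
\[ \|f\|_V=\operatorname*{ess\,sup}_{\sigma}\Big(\sum_{g\in G}f(g\sigma)^2\Big)^{1/2}<\infty. \]
This is the dual of the separable Banach space $L^1(X,\ell^2(G))$, and the action of $H$ on $V$ is dual to an isometric action on that space. By \eqref{eq:defect}, $\delta\theta$ is a bounded cocycle with values in $V$. The next lemma adapts the injectivity of induction from \cite{MS}.

\begin{lemma}\label{lem:nonzero}
The class of $\delta\theta$ in $H^2_b(H,V)$ is non-zero.
\end{lemma}

\begin{proof}
Suppose that $\delta\theta=\delta\beta$, where $\beta:H\times H\to V$ is equivariant and has norm at most $M$ everywhere. Write $\beta_\sigma(x,y)=\beta(x,y)(\sigma)$ and $j_\sigma=\iota_\sigma\circ\kappa_\sigma:G\to G$. By \eqref{eq:equiv} we have $j_{h\sigma}=j_\sigma$ and $j_{g\sigma}(ga)=gj_\sigma(a)$. For $a,b\in G$ set
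\begin{align*}
P_\sigma(a,b)&=\delta\omega(a,b,j_\sigma b)+\delta\omega(a,j_\sigma b,j_\sigma a)\\
&=\omega(a,b)-\omega(j_\sigma a,j_\sigma b)+\omega(b,j_\sigma b)-\omega(a,j_\sigma a).
\end{align*}
The second expression shows that $\delta P_\sigma(a,b,c)=\delta\omega(a,b,c)-\delta\omega(j_\sigma a,j_\sigma b,j_\sigma c)$. Hence the function
\[ \gamma_\sigma(a,b)=\beta_\sigma(\kappa_\sigma a,\kappa_\sigma b)+\mathbf 1_{\Sigma'}(\sigma)P_\sigma(a,b) \]
satisfies $\delta\gamma_\sigma=\mathbf 1_{\Sigma'}(\sigma)\delta\omega$. It also satisfies $\gamma_{h\sigma}=\gamma_\sigma$ for $h\in H$. Using \eqref{eq:equiv}, the first expression for $P_\sigma$ and Lemma \ref{lem:omega}(1), we get
\[ \Big(\sum_{g\in G}\gamma_{g\sigma}(ga,gb)^2\Big)^{1/2}\leq M+2D. \]

Now let $\gamma(a,b)=\int_Y\gamma_\sigma(a,b)\,dm(\sigma)$, so that $\delta\gamma=m(Y\cap\Sigma')\,\delta\omega$. For $g\in G$, the set $gY$ is another fundamental domain for $H$. Therefore $\gamma(ga,gb)=\int_Y\gamma_{g\sigma}(ga,gb)\,dm(\sigma)$, and Minkowski's inequality gives
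\[ \Big(\sum_{g\in G}\gamma(ga,gb)^2\Big)^{1/2}\leq m(Y)(M+2D). \]
Since $m(Y\cap\Sigma')>0$, this contradicts Lemma \ref{lem:omega}(2).
\end{proof}

To pass from $L^1(\Sigma)$ to $\ell^1(H)$ we use the following result of Burger and Monod \cite[Corollary 9]{BM}. A \emph{coefficient module} is the dual of a separable isometric Banach module. If $H$ is finitely generated and $\alpha:V_1\to V_2$ is an injective, weak$^*$-continuous morphism of coefficient modules with $V_2$ separable, then the induced map $H^2_b(H,V_1)\to H^2_b(H,V_2)$ is injective.

\begin{theorem}\label{thm:cocycle}
A finitely presented group $H$ which is measure equivalent to an acylindrically hyperbolic group has an unbounded quasi-cocycle with values in $\ell^1(H)$.
\end{theorem}

\begin{proof}
For $\varphi\in L^\infty(Y)$ set
\[ q_\varphi(x,y)(h)=\int_Y\theta(x,y)(h\sigma)\,\varphi(\sigma)\,dm(\sigma). \]
By Lemma \ref{lem:theta}, $q_\varphi$ is a quasi-cocycle with values in $\ell^1(H)$. Suppose that every $q_\varphi$ is bounded. By the uniform boundedness principle, there is $M$ such that $\|q_\varphi(x,y)\|_1\leq M\|\varphi\|_\infty$ for all $x,y$ and $\varphi$.

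Choose functions $\varphi_i$, for $i\in\mathbb N$, with $\|\varphi_i\|_\infty\leq2^{-i}$ and with dense span in $L^2(Y)$. The formula
\[ \alpha(f)(h,i)=\int_Yf(h\sigma)\,\varphi_i(\sigma)\,dm(\sigma) \]
defines a bounded, injective, equivariant operator $L^2(\Sigma)\to\ell^2(H\times\mathbb N)$. The inclusion $V\subseteq L^2(\Sigma)$ is adjoint to the inclusion $L^2(\Sigma)\subseteq L^1(X,\ell^2(G))$, so the restriction of $\alpha$ to $V$ is weak$^*$-continuous. Now $\alpha\circ\delta\theta$ is the coboundary of $(q_{\varphi_i})_{i\in\mathbb N}$, which is bounded by $M$ in $\ell^1(H\times\mathbb N)$, and hence in $\ell^2(H\times\mathbb N)$. By the result of Burger and Monod, the class of $\delta\theta$ in $H^2_b(H,V)$ is zero. This contradicts Lemma \ref{lem:nonzero}.
\end{proof}

\begin{remark}
The presentation was used only to know that closed paths are sums of triangles in real homology. So Theorem \ref{thm:cocycle}, and with it Theorem \ref{thm:main}, holds more generally for groups of type $FP_2$.
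\end{remark}

\section{Quasi-cocycles give stable subgroups}\label{sec:morse}

In this section $H$ is a finitely generated non-amenable group with word metric $d$, and $q$ is an unbounded quasi-cocycle on $H$ with values in $\ell^1(H)$. Unmarked norms are $\ell^1$-norms, and we write $\|f\|_Z=\sum_{h\in Z}|f(h)|$ for $Z\subseteq H$.

We will find many long steps each of which carries a definite amount of $q$ on a small ``core''. When such steps are concatenated at random, the contributions of their cores rarely cancel. A path that stays far from the cores picks up these contributions only through the defect, which forces it to be long.

We may assume that each $q(x,y)$ is finitely supported. Indeed, choose $\epsilon(w)=\epsilon(w^{-1})>0$ so that the entries of $q(1,w)$ smaller than $\epsilon(w)$ in absolute value have total mass at most $1$, and delete from $q(x,y)$ the entries smaller than $\epsilon(x^{-1}y)$ in absolute value. This is a bounded change that preserves equivariance and antisymmetry. After rescaling, we may also assume that the defect is at most $1$. Thus
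\begin{equation}\label{eq:sum}
\Big\|q(x_0,x_k)-\sum_{i=1}^kq(x_{i-1},x_i)\Big\|\leq k-1
\end{equation}
for all $k\geq 1$ and $x_0,\dots,x_k\in H$. In particular, there is $L\geq1$ with $\|q(x,y)\|\leq L\,d(x,y)$ for all $x,y$.

We begin with a standard consequence of the coarea formula.

\begin{lemma}\label{lem:coarea}
Suppose that $H$ is one-ended. If $f:H\to\mathbb R$ satisfies $\|xf-f\|<\infty$ for all $x\in H$, then $f-t_0\in\ell^1(H)$ for some constant $t_0$.
\end{lemma}

\begin{proof}
Consider the Cayley graph defined by left multiplication, and let $b(t)$ be the number of edges leaving $\{f>t\}$. The hypothesis gives $\int_{\mathbb R} b(t)\,dt<\infty$. As $H$ is one-ended, $\{f>t\}$ is finite or cofinite for almost every $t$. Let $t_0$ be the infimum of those $t$ for which it is finite. Then $t_0\in\mathbb R$, since otherwise $b\geq1$ almost everywhere on a half-line. By non-amenability, there is a constant $C$ such that $|\{f>t\}|\leq Cb(t)$ for $t>t_0$, and $|\{f\leq t\}|\leq Cb(t)$ for almost every $t<t_0$. Integrating, we get $\|f-t_0\|\leq C\int b$.
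\end{proof}

The next lemma provides the steps and their cores. For a probability measure $\nu$ on $H$, let $\rho(\nu)$ be the norm of convolution by $\nu$ on $\ell^2(H)$. It bounds all atoms of $\nu$, it is submultiplicative, and it does not change when $\nu$ is reflected.

\begin{lemma}\label{lem:core}
Suppose that $H$ is one-ended. There are $a\in H$ and a finite set $Z\subseteq H$ with the following property. For every $\epsilon>0$ there are a finitely supported probability measure $\nu$ on $H$ and $J\geq1$ such that $J\rho(\nu)\leq\epsilon$ and, for all $u,v$ in the support of $\nu$,
\[ d(v,au)\leq J\qquad\text{and}\qquad\|q(v,au)\|_Z\geq4. \]
\end{lemma}

\begin{proof}
Let $\mu$ be the uniform measure on a finite symmetric generating set. By Kesten's theorem, $\rho(\mu)<1$. Choose finite sets $Z_1\subseteq Z_2\subseteq\cdots$ exhausting $H$, with $1\leq|Z_n|\leq\sqrt n$.

For $u$ in the support of $\mu^{*n}$, the entries of $q(1,u)$ lie in $[-Ln,Ln]$. Cut this interval into pieces of length at most $1/|Z_n|$, and sort the elements $u$ according to the pieces containing the entries of $q(1,u)$ on $Z_n$. There are $e^{o(n)}$ classes, so one of them, say $A_n$, has $\mu^{*n}(A_n)\geq e^{-o(n)}$. Let $\nu_n$ be $\mu^{*n}$ conditioned on $A_n$. Since $\nu_n\leq\mu^{*n}/\mu^{*n}(A_n)$, the norms $\rho(\nu_n)$ decay exponentially. Pick $u_n\in A_n$ and set $f_n=q(1,u_n)$. Then
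\begin{equation}\label{eq:class}
\|q(1,u)-f_n\|_{Z_n}\leq1\qquad\text{for all }u\in A_n.
\end{equation}

We claim that there are $a\in H$ and a finite set $Z$ such that
\begin{equation}\label{eq:large}
\|q(1,a)+af_n-f_n\|_Z\geq8
\end{equation}
for infinitely many $n$. Suppose not. Taking $Z=\{1\}$ and $a=h^{-1}$, we see that $f_n(h)-f_n(1)$ is bounded in $n$ for each $h$. So a subsequence of $f_n-f_n(1)$ converges pointwise to some function $f$, and $\|q(1,a)+af-f\|\leq8$ for all $a\in H$. By Lemma \ref{lem:coarea}, $f-t_0\in\ell^1(H)$ for some $t_0$. Then $\|q(1,a)\|\leq8+2\|f-t_0\|$ for all $a$, which is impossible as $q$ is unbounded. This proves the claim.

Take $n$ satisfying \eqref{eq:large} and large enough that $Z\cup a^{-1}Z\subseteq Z_n$. For $u,v\in A_n$, the vector $q(v,au)$ is within $2$ of $-q(1,v)+q(1,a)+aq(1,u)$, by \eqref{eq:sum}. So \eqref{eq:class} and \eqref{eq:large} give $\|q(v,au)\|_Z\geq8-2-2=4$. We take $\nu=\nu_n$ and $J=2n+d(1,a)$. If $n$ is large enough, then $J\rho(\nu)\leq\epsilon$.
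\end{proof}

We can now concatenate the steps. In the following lemma, $T$ is the universal cover of a rose with two subdivided petals, $d_T$ is its path metric, and the free group $F_2$ acts on $T$ by deck transformations.

\begin{lemma}\label{lem:tree}
Suppose that $H$ is one-ended. For a suitable subdivision there are a homomorphism $F_2\to H$, an equivariant map $p$ from the vertices of $T$ to $H$, a set $C\subseteq H$ contained in a bounded neighbourhood of the image of $p$, and a constant $N$, such that for all vertices $y,y'$ we have
\[ d_T(y,y')\leq N+\|q(p(y),p(y'))\|_C. \]
\end{lemma}

\begin{proof}
Take $a$ and $Z$ from Lemma \ref{lem:core}. Choose $\nu$ and $J$ as in that lemma so that $\rho=\rho(\nu)$ satisfies $\rho<1$ and
\begin{equation}\label{eq:small}
6\big(|Z|LJ+|Z|^2\big)\frac{\rho}{1-\rho}\leq\frac1{100}.
\end{equation}
Subdivide each petal into $N$ oriented edges, where $N\geq2$ will be specified below. For each of the $2N$ edges $e$, choose $u_e$ and $v_e$ according to $\nu$, all independently, and label $e$ by $v_e^{-1}au_e$. Lift the labels to $T$. They define a homomorphism $F_2\to H$ and an equivariant map $p$ such that, for each edge $e$ of $T$ going from $e^-$ to $e^+$,
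\[ p(e^-)=c_ev_e\qquad\text{and}\qquad p(e^+)=c_eau_e \]
for some $c_e\in H$. We set
\[ q_e=q(p(e^-),p(e^+)),\qquad C_e=c_eZ,\qquad C=\bigcup_eC_e. \]
Then $\|q_e\|\leq LJ$ and $\|q_e\|_{C_e}\geq4$. We call $C_e$ the \emph{core} of $e$.

Since $\nu$ and all the $q(x,y)$ have finite support, there is a finite set $\Xi\subseteq H$, independent of $N$ and of the random choices, such that
\[ W_e:=C_e\cup\operatorname{supp}q_e\subseteq p(y)\Xi \]
for each endpoint $y$ of each edge $e$. So there is $M$, also independent of $N$, such that
\begin{equation}\label{eq:M}
W_e\cap W_{e'}\neq\emptyset\quad\Longrightarrow\quad\|q(p(y),p(y'))\|\leq M
\end{equation}
for all endpoints $y$ of $e$ and $y'$ of $e'$. We fix $N>M$.

\emph{Nearby edges.} Say that distinct edges $e,e'$ of $T$ have \emph{gap} $k$ if the shortest path containing both has $k+1$ edges. A geodesic with at most $N$ edges projects injectively to the edges of the rose. Also, given $e$ and $k<N$, at most $6$ edges have gap $k$ with $e$.

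Suppose that $e,e'$ have gap $k<N$, and let $y$ be the endpoint of $e'$ closest to $e$. The element $c_e^{-1}p(y)$ is the product of one of $v_e$, $au_e$ with $k-1$ labels or inverses of labels. These factors are independent, so the law of $c_e^{-1}p(y)$ has all its atoms at most $\rho^k$. Moreover, $c_e^{-1}p(y)$ is independent of the pair $(u_{e'},v_{e'})$, and this pair determines $p(y)^{-1}q_{e'}$ and $p(y)^{-1}C_{e'}$. Conditioning on it, we get
\[ \mathbb E\,\|q_{e'}\|_{C_e}\leq|Z|LJ\rho^k,\qquad\mathbb P(C_e\cap C_{e'}\neq\emptyset)\leq|Z|^2\rho^k. \]

Call $e$ \emph{clean} if, as $e'$ ranges over the edges having gap less than $N$ with $e$, each $C_{e'}$ is disjoint from $C_e$ and $\sum_{e'}\|q_{e'}\|_{C_e}\leq1$. This depends only on the image of $e$ in the rose. By Markov's inequality and \eqref{eq:small}, each edge fails to be clean with probability at most $1/100$. So we can fix labels for which at most $N/50$ edges of the rose are not clean. A geodesic of $T$ with $k\geq N$ edges is a union of at most $2k/N$ geodesics with at most $N$ edges. Hence at least $24k/25$ of its edges are clean.

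\emph{Distant edges.} A \emph{chord} is a pair of edges $e,e'$ with gap at least $N$ such that $W_e\cap W_{e'}\neq\emptyset$. Consider a geodesic from $y$ to $y'$ with $k\geq N$ edges, no two of which form a chord. The cores of its clean edges are pairwise disjoint. On each of them, the signed sum of the $q_e$ along the geodesic has norm at least $4-1=3$. So \eqref{eq:sum} gives
\begin{equation}\label{eq:lower}
\|q(p(y),p(y'))\|_C\geq3\cdot\frac{24k}{25}-k\geq k.
\end{equation}

Suppose that there is a chord. Choose one with minimal gap $k\geq N$, and let $e_0,\dots,e_k$ be the shortest path containing it. No two of $e_0,\dots,e_{k-1}$ form a chord, and the geodesic they make up joins an endpoint of $e_0$ to an endpoint of $e_k$. Now \eqref{eq:lower} and \eqref{eq:M} give $k\leq M<N$, a contradiction. So there are no chords, and \eqref{eq:lower} holds for every geodesic with at least $N$ edges. This proves the lemma.
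\end{proof}

What remains is the usual passage from superlinear divergence to the Morse property, as in \cite{DMS}.

\begin{theorem}\label{thm:morse}
A finitely generated non-amenable group $H$ which has an unbounded quasi-cocycle with values in $\ell^1(H)$ contains a stable free subgroup of rank two.
\end{theorem}

\begin{proof}
If $H$ has infinitely many ends, then it splits over a finite subgroup by Stallings' theorem, and so it is acylindrically hyperbolic. In this case the statement follows from \cite[Theorem 2.24]{DGO} and \cite[Theorem 2]{Si:qc}. We may thus assume that $H$ is one-ended.

Take $p$, $C$ and $N$ from Lemma \ref{lem:tree}, and let $P$ be the image of $p$. The map $p$ is $J$-Lipschitz for some $J\geq 1$, and $d_T(y,y')\leq N+L\,d(p(y),p(y'))$. So $p$ is a quasi-isometric embedding. It follows that $F_2\to H$ is injective, and that its image is undistorted and at finite Hausdorff distance from $P$. We are left to show that $P$ is Morse.

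Fix $\lambda\geq1$. It suffices to consider edge paths with endpoints on $P$ in which every subpath, say from $z$ to $z'$, has length at most $\lambda d(z,z')+\lambda$. Fix an integer $\ell\geq2\lambda J$. Since $q$ is equivariant with finitely supported values, and $C$ lies in a bounded neighbourhood of $P$, there is an integer $R$ such that
\[ \|q(z,z')\|_C=0\qquad\text{whenever }d(z,z')\leq\ell\text{ and }d(z,P)\geq R. \]

Consider a subpath of length $\Lambda\geq 1$ which stays at distance at least $R$ from $P$, and whose endpoints $z,z'$ are at distance exactly $R$ from points $p(y),p(y')$. Cut it into at most $\Lambda/\ell+1$ pieces of length at most $\ell$. By \eqref{eq:sum} we have $\|q(z,z')\|_C\leq\Lambda/\ell$. Lemma \ref{lem:tree} then gives
\[ d_T(y,y')\leq N+\Lambda/\ell+2LR+2, \]
and therefore
\[ \Lambda\leq\lambda\big(2R+J\,d_T(y,y')\big)+\lambda\leq\frac\Lambda2+\lambda\big(2R+J(N+2LR+2)+1\big). \]
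So $\Lambda$ is bounded independently of the path, and the whole path lies in a bounded neighbourhood of $P$.
\end{proof}

Finally, we put the two sections together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Item (1) is Theorem \ref{thm:cocycle}. Acylindrically hyperbolic groups are non-amenable, and amenability is a measure equivalence invariant \cite{Furman}. So $H$ is non-amenable, and item (2) follows from Theorem \ref{thm:morse}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In both cases $H$ is semihyperbolic, see \cite{HHP} for the injective case, and so it is finitely presented. By Theorem \ref{thm:main}, $H$ is not virtually cyclic and it contains a Morse element $h$.

A group which is not virtually cyclic, acts properly and coboundedly on an injective space, and contains a Morse ray, is acylindrically hyperbolic \cite{SZ}. This settles the injective case.

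In the CAT(0) case, an axis of $h$ is a Morse geodesic, so it is strongly contracting \cite{CS}, and $h$ is a rank one isometry \cite[Theorem 5.4]{BF}. A group which is not virtually cyclic and acts properly on a proper CAT(0) space with a rank one isometry is acylindrically hyperbolic \cite{Si:contr}. This settles the CAT(0) case. It also shows that a CAT(0) group with a rank one isometry, unless virtually cyclic, satisfies the hypothesis on the other group in the corollary. Hence every CAT(0) group measure equivalent to it has a rank one isometry.
\end{proof}

\end{document}
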